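\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[top=1in,bottom=1in,left=1.25in,right=1.25in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\Prb}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\OPT}{\mathsf{OPT}}
\newcommand{\SDP}{\mathsf{SDP}}
\newcommand{\flt}{\mathsf{flat}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\norm}[1]{\lVert #1\rVert}

\begin{document}

\title{Optimal Inapproximability of Quadratic Programming\\ and of the $\infty\to2$ Norm on Subspaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Given a symmetric $n\times n$ matrix $A$ with zero diagonal, the quadratic programming problem asks for
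\[
\OPT(A):=\max_{x\in\{-1,1\}^n}x^TAx .
\]
This is the case $p=\infty$ of the $L_p$-Grothendieck problem. An $O(\log n)$-approximation has been known for over two decades. The best hardness factor was $(\log n)^{1-o(1)}$, under the assumption that NP has no quasi-polynomial time algorithms [Minzer and Zheng, STOC'24].

We determine the approximability of the problem, including the leading constant. For every $\eps>0$, it is NP-hard to approximate $\OPT(A)$ within $(1-\eps)\ln n$. A new rounding of the standard semidefinite relaxation achieves $(1+o(1))\ln n$. We also show that the Grothendieck constant of the complete graph on $n$ vertices is $(1+o(1))\ln n$.

The hardness comes from a result on norm ratios. It is NP-hard to distinguish a subspace of $\R^N$ that contains a $\pm1$ vector from a subspace in which every vector has a coordinate at least $\sqrt{(2-\eps)\ln N}$ times its root mean square. This gives the sharp threshold $\sqrt{2\ln N}$ for the radius of a symmetric polytope and for the width of a point set. All reductions are deterministic.

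\section{Introduction}

We consider the maximization of a quadratic form over the hypercube, together with its relaxation
\[
\SDP(A):=\max\{\langle A,X\rangle : X\succeq0,\ X_{ii}=1\text{ for all }i\}.
\]
Throughout, $A$ is symmetric and has zero diagonal. The supremum of $\SDP(A)/\OPT(A)$ over nonzero $n\times n$ matrices of this kind is the Grothendieck constant $K(K_n)$ of the complete graph \cite{AMMN}. The problem includes finding the ground state of an Ising model with arbitrary couplings, and it governs the approximability of correlation clustering \cite{CW}.

Our starting point is the work of Bhattiprolu, Ghosh, Guruswami, Lee and Tulsiani \cite{BGGLT} on matrix $p\to q$ norms. They derive their results from a single gap, which builds on \cite{GRSW,BRS}: either a given subspace contains a $\pm1$ vector, or none of its vectors is much flatter than a Gaussian, as measured by a fixed moment. That gap yields sharp constants, but its reduction has polynomial size only for constant accuracy. We prove a gap of the same kind at the far end of the Gaussian tail, where the probabilities involved are inverse polynomial.

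\paragraph{Quadratic programming.}
For constant $p\ge2$, maximizing a quadratic form over the $\ell_p$ ball is well understood. The threshold is $\gamma_p^2$, where $\gamma_p$ is the $p$-th norm of a standard Gaussian \cite{KNS,GRSW}.

For $p=\infty$, approximation within $O(\log n)$ was obtained by Nemirovski, Roos and Terlaky \cite{NRT}, Megretski \cite{Meg}, and Charikar and Wirth \cite{CW}. Alon, Makarychev, Makarychev and Naor \cite{AMMN} proved $K(K_n)=\Theta(\log n)$; see also \cite{KO}.

Arora, Berger, Hazan, Kindler and Safra \cite{ABHKS} proved hardness within $(\log n)^{\gamma}$ for some $\gamma>0$. Khot and Safra \cite{KS} raised the exponent to $1/6-o(1)$, and Minzer and Zheng \cite{MZ} raised it to $1-o(1)$. These three reductions take quasi-polynomial time, and the improvements came from better tradeoffs between alphabet size and soundness in PCPs. To our knowledge, no power of $\log n$ was known to be NP-hard, and hardness within $\Omega(\log n)$ was not known under any standard assumption. We prove both.

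\begin{theorem}\label{thm:hard}
For every $\eps>0$, it is NP-hard to approximate $\OPT(A)$ within a factor of $(1-\eps)\ln n$.
\end{theorem}

The leading constant is optimal.

\begin{theorem}\label{thm:alg}
We have $K(K_n)=(1+o(1))\ln n$. Moreover, a randomized polynomial time algorithm finds $x\in\{-1,1\}^n$ with $x^TAx\ge(1-o(1))\,\SDP(A)/\ln n$ with high probability.
\end{theorem}

Thus $\ln n$ is the exact threshold for quadratic programming, as it is for set cover \cite{Feige}.

\paragraph{Norm ratios on subspaces.}
For an $N\times d$ matrix $M$, define
\[
\flt(M):=\max_{w:\,Mw\neq0}\frac{\norm{Mw}_{L_2}}{\norm{Mw}_\infty},
\]
where $\norm{\cdot}_{L_2}$ is the root mean square. This is the $\infty\to2$ norm of the identity map restricted to the column space of $M$. It is at most $1$, with equality exactly when the column space contains a $\pm1$ vector. Theorem~\ref{thm:hard} follows from the next result, which is our main technical theorem.

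\begin{theorem}\label{thm:flat}
For every $\eps>0$, it is NP-hard to distinguish the following cases for an integer matrix $M$ with $N$ rows.
\begin{itemize}
\item (Completeness) $Mw\in\{-1,1\}^N$ for some $w$.
\item (Soundness) $\norm{Mw}_\infty^2\ge(2-\eps)\ln N\cdot\norm{Mw}_{L_2}^2$ for every $w$.
\end{itemize}
\end{theorem}

The Gaussian rounding of \cite{NRT} approximates $\flt(M)$ within $(1+o(1))\sqrt{2\ln N}$, so this is sharp too. The same thresholds hold for two classical geometric problems. For these, Brieden \cite{Bri} and Varadarajan, Venkatesh, Ye and Zhang \cite{VVYZ} had given hardness results up to a small power of $\log N$.

\begin{corollary}\label{cor:apps}
Let $\eps>0$.
\begin{enumerate}
\item Given $a_1,\dots,a_N\in\mathbb Q^d$, it is NP-hard to approximate within $\sqrt{(2-\eps)\ln N}$ either the Euclidean radius of the polytope $\{x:|\langle a_i,x\rangle|\le1\text{ for all }i\}$ or the width of the set $\{\pm a_i\}$. Both can be approximated within $(1+o(1))\sqrt{2\ln N}$ in polynomial time.
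\item It is NP-hard to approximate maximum correlation clustering on $n$ points within $c\log n$, for an absolute constant $c>0$. This matches the algorithm of \cite{CW}.
\end{enumerate}
\end{corollary}

\paragraph{The hypercontractive case.}
Theorem~\ref{thm:flat} concerns \emph{minimizing} the ratio of a higher norm to the Euclidean norm on a subspace. \emph{Maximizing} $\norm{f}_{L_q}/\norm{f}_{L_2}$ for $2<q<\infty$ is the $2\to q$ norm problem \cite{BBHKSZ}; see \cite{HT} for recent algorithms. Its NP-hardness within constant factors is the main question left by \cite{BGGLT}, and we do not settle that question here.

\subsection{Proof Overview}

\paragraph{Where earlier reductions lose.}
The reduction of \cite{ABHKS} attaches a long code to each vertex of a Label Cover instance. The gap it produces is limited by the soundness of the instance, while $\log n$ is at least the alphabet size. A factor $\log n$ therefore calls for soundness nearly inverse linear in the alphabet size. The reductions of \cite{GRSW,BRS,BGGLT} use long codes as well. They also need smooth Label Cover, to prevent many small coefficients from cancelling a large one. We use neither long codes nor smoothness, and we need no relation between soundness and alphabet size.

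\paragraph{Our reduction.}
There is a variable $w(u,a)$ for each left vertex $u$ and label $a$. A row of $M$ belongs to a right vertex $v$. For \emph{each} possible value $b$ of $v$, the row chooses a \emph{separate} neighbor $u$. It then adds, with random signs, the variables $w(u,a)$ whose label $a$ projects to $b$.

If $w$ encodes a satisfying labeling, then all neighbors agree on the value of $v$. Exactly one term survives, and the row equals $\pm1$. If the neighbors disagree, the row is a sum of many independent symmetric terms, and its tails are at least as heavy as those of a Gaussian. The signs rule out cancellation. Hence, if all rows are bounded by $1$, then all but about $1/(2\ln N)$ of the squared mass at $v$ lies on polylogarithmically many values. Soundness $1/\mathrm{polylog}$ then shows that these values carry negligible mass.

\paragraph{The sharp constant.}
We need $N$ explicit rows that reach a Gaussian tail of probability $N^{-1+\eps}$. We hash the values into $O(\log N)$ groups and use constant-wise independence inside each group. This follows the hitting sets for rectangles and halfspaces in \cite{LLSZ,RS}, but we cannot afford their polynomial loss in size.

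Each group therefore picks its own seed from a common pairwise independent sequence \cite{CG}. Picking position $\beta$ costs $\ln\beta$, and we keep all choices whose total cost is within a budget. As in rejection sampling \cite{HJMR}, the cost of biasing a group is close to a relative entropy. An exponential tilt bounds that entropy by its Gaussian value.

\paragraph{From $2\ln N$ to $\ln n$.}
As in \cite{ABHKS}, we enforce the subspace by a penalty and remove the diagonal by duplicating variables. This gives $n\approx N^2$, which turns $2\ln N$ into $\ln n$.

The loss is inherent. Our algorithm truncates a Gaussian vector at $\sqrt{\ln n}$, so that about $\sqrt n$ coordinates are affected. It then uses the dual solution of the relaxation to repair the damage, moving each coordinate by $o(1)$.

\section{Preliminaries and Notation}

\subsection{Norms and Quadratic Forms}
For $f\in\R^N$, we write $\norm f_{\ell_2}^2=\sum_if_i^2$ and $\norm f_{L_2}^2=\norm f_{\ell_2}^2/N$. The notation $o(1)$ refers to growing instance size, with the accuracy parameters held fixed.

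\begin{observation}\label{obs:cube}
Given $y\in[-1,1]^n$, one can find in polynomial time $x\in\{-1,1\}^n$ with $x^TAx\ge y^TAy$.
\end{observation}
\begin{proof}
The form is affine in each coordinate, since the diagonal is zero. Move the coordinates one at a time to the better endpoint.
\end{proof}

We write $D(\nu\|\mu)$ for relative entropy in nats. We use the standard inequality
\begin{equation}\label{eq:dv}
\E_\nu Z\le D(\nu\|\mu)+\ln\E_\mu e^{Z}.
\end{equation}

\subsection{Label Cover}
An instance of size $m$ is a bipartite multigraph $(U,V,E)$ with no isolated vertices and at most $m$ edges, with a map $\pi_e:[m]\to[m]$ for every edge. We write $u_e\in U$ and $v_e\in V$ for the endpoints of $e$. A labeling $\ell:U\cup V\to[m]$ satisfies $e$ if $\pi_e(\ell(u_e))=\ell(v_e)$. The value of the instance is the largest fraction of edges satisfied by a labeling.

The following theorem, which builds on \cite{MR}, is the only PCP result that we use.

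\begin{theorem}[Dinur and Steurer \cite{DS}]\label{thm:lc}
For every constant $c>0$, it is NP-hard to distinguish Label Cover instances of size $m$ and value $1$ from those of value at most $(\log m)^{-c}$.
\end{theorem}

\section{Hardness of the $\infty\to2$ Norm on Subspaces}

This section proves Theorem~\ref{thm:flat}. Fix a rational $0<\eta\le1/20$, and set
\[
\kappa=\lceil\eta^{-3}\rceil,\qquad k=64\kappa .
\]
Take an instance from Theorem~\ref{thm:lc} with $c=6$. We assume that $m$ is sufficiently large in terms of $\eta$.

\subsection{Reduction and Completeness}

The columns of $M$ are indexed by $U\times[m]$. We write $w_u=(w(u,a))_{a\in[m]}$.

\paragraph{Seeds.}
Let $\F$ be the smallest field of characteristic two with at least $m^2$ elements. Regard each of $[m]$ and $[m]^2$ as a subset of $\F$. For each $v\in V$, fix a map $\phi_v$ from $\F$ onto the edges at $v$ whose fibers differ in size by at most one.

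A \emph{seed} is a pair $s=(\alpha,\zeta)$ of polynomials of degree less than $k$ over $\F$. Let $S$ be the set of seeds. A seed defines edges and signs by
\[
e_{v,s}(b)=\phi_v(\alpha(b)),\qquad z_s(b,a)=(-1)^{\text{first bit of }\zeta(b,a)}\qquad(a,b\in[m]).
\]
For a uniform seed, the edges are $k$-wise independent, the signs are $k$-wise independent and unbiased, and the two families are independent of each other. Define the linear form
\[
X_{v,b}(s)=\sum_{a\in\pi_e^{-1}(b)}z_s(b,a)\,w(u_e,a),\qquad\text{where }e=e_{v,s}(b).
\]
Identify $S$ with the field of order $|\F|^{2k}$, and list its elements as $\lambda_1,\dots,\lambda_{|S|}$.

\paragraph{Groups.}
Let $L$ be the power of two with $\ln|S|\le L<2\ln|S|$, so that $L=\Theta_\eta(\log m)$. Let $\mathcal H$ be the pairwise independent family of $|\F|^2$ functions $[m]\to[L]$ obtained by keeping the first $\log_2L$ bits of an affine map of $\F$. For $h\in\mathcal H$ and $j\in[L]$, put
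\[
Y_{v,h,j}(s)=\sum_{b:\,h(b)=j}X_{v,b}(s).
\]

\paragraph{Rows.}
Let $Q=\lceil e^{(1+2\eta)\kappa L}\rceil$ and
\[
\mathcal B=\Big\{\beta\in\{1,\dots,|S|\}^L:\ \prod_{j}\beta_j\le Q\Big\}.
\]
There is one row for each tuple
\[
(e_0,h,s,s',\beta,\xi)\in E\times\mathcal H\times S\times S\times\mathcal B\times\{-1,1\}^L .
\]
With $v=v_{e_0}$, the corresponding coordinate of $Mw$ is
\begin{equation}\label{eq:row}
\sum_{j=1}^L\xi_j\,Y_{v,h,j}(s+\lambda_{\beta_j}s').
\end{equation}
We say that this row \emph{belongs to} $v$.

\begin{lemma}[Size]\label{lem:size}
The number $N$ of rows satisfies $\ln N\le(1+5\eta)\kappa L$. The matrix $M$ can be written down in time $m^{O_\eta(1)}$.
\end{lemma}
\begin{proof}
We have
\[
|\mathcal B|\le\sum_{\beta\in\mathbb Z_{\ge1}^L}\Big(\frac{Q}{\prod_j\beta_j}\Big)^{1+\eta}\le Q^{1+\eta}(2/\eta)^L .
\]
Also $|E||\mathcal H|\le|\F|^3\le|S|\le e^L$. Therefore
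\[
\ln N\le(1+\eta)\ln Q+L\ln(2/\eta)+4L\le(1+5\eta)\kappa L
\]
by the choice of $\kappa$. This is $O_\eta(\log m)$. The set $\mathcal B$ can be listed by depth-first search, since every prefix with product at most $Q$ extends to a member of $\mathcal B$.
\end{proof}

\begin{lemma}[Completeness]
If a labeling $\ell$ satisfies every edge, then $Mw\in\{-1,1\}^N$ for the vector $w$ with $w(u,a)=1$ if $a=\ell(u)$ and $w(u,a)=0$ otherwise.
\end{lemma}
\begin{proof}
Every edge $e$ at $v$ has $\pi_e(\ell(u_e))=\ell(v)$. So for every seed, $X_{v,b}(s)$ is $\pm1$ if $b=\ell(v)$ and is $0$ otherwise. Each value $b$ occurs exactly once in \eqref{eq:row}.
\end{proof}

\subsection{Soundness}

Let $\mu$ be the following distribution on edges: choose $e_0\in E$ and $t\in\F$ uniformly, and output $\phi_{v_{e_0}}(t)$. Then $0<\mu(e)\le2/|E|$ for every $e$. In expectations over $v$, the vertex is distributed as $v_{e_0}$.

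For a vector $w$, define the mass of the value $b$ at $v$ by
\[
p_v(b):=\E_s\,X_{v,b}(s)^2=\E_{e\sim\mu}\Big[\sum_{a\in\pi_e^{-1}(b)}w(u_e,a)^2\ \Big|\ v_e=v\Big].
\]

\begin{lemma}\label{lem:second}
The mean square of $Mw$ over the rows that belong to $v$ is $\sum_bp_v(b)$. Consequently
\begin{equation}\label{eq:l2}
\norm{Mw}_{L_2}^2=\E_v\sum_bp_v(b)=\E_{e\sim\mu}\norm{w_{u_e}}_{\ell_2}^2 .
\end{equation}
Moreover, $\norm{w_u}_{\ell_2}\le\norm{Mw}_\infty$ for every $u\in U$.
\end{lemma}
\begin{proof}
Averaging over $\xi$ removes the cross terms between groups. Each $s+\lambda_{\beta_j}s'$ is a uniform seed, and pairwise independence of the signs removes the cross terms inside a group. This proves the first statement and \eqref{eq:l2}.

For the last statement, take an edge $e=(u,v)$ and $t\in\F$ with $\phi_v(t)=e$. Consider the rows belonging to $v$ with $s'=0$, with all $\xi_j=1$, and with $s=(\alpha,\zeta)$ where $\alpha$ is the constant polynomial $t$. Such a row equals $\sum_az_s(\pi_e(a),a)\,w(u,a)$. Its mean square over $\zeta$ is $\norm{w_u}_{\ell_2}^2$.
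\end{proof}

Call $b$ \emph{light} at $v$ if $p_v(b)\le L^{-4}$, and \emph{heavy} otherwise. We first bound the light mass. The next lemma describes the cost of biasing one group. It is proved in Appendix~\ref{app:tilt}.

\begin{lemma}\label{lem:tilt}
Let $\sigma>0$, and let $Y$ be a random variable with finitely many values such that
\[
\E Y^{2i}\ge\tfrac12(2i-1)!!\,\sigma^{2i}\qquad\text{for }1\le i\le k/2 .
\]
Put $c(y)=-\ln\Prb[|Y|\ge y]$. Then there is a random threshold $y$, taking values in the support of $|Y|$, with
\[
\E\,y\ge\sigma\sqrt{2\kappa}\qquad\text{and}\qquad\E\,c(y)\le\kappa':=\frac{\kappa+\ln(4/\eta)}{1-\eta}.
\]
\end{lemma}

\begin{lemma}[Light values]\label{lem:light}
Suppose $\norm{Mw}_\infty\le1$. Then for every $v\in V$, the total mass $P$ of the values that are light at $v$ satisfies
\[
P\le\frac1{2(1-\eta)^3\kappa L}.
\]
\end{lemma}
\begin{proof}
We may assume $P\ge1/(2\kappa L)$. Set $\sigma^2=(1-\eta)P/L$. We will construct a row whose value is at least $(1-\eta)L\sigma\sqrt{2\kappa}$.

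\smallskip\noindent\emph{Choosing the groups.}
For random $h\in\mathcal H$, the light mass in a given group has mean $P/L$ and variance at most $L^{-4}P/L$. By Chebyshev's inequality and a union bound, the probability that some group has light mass below $\sigma^2$ is at most
\[
L\cdot\frac{L^{-4}P/L}{(\eta P/L)^2}\le\frac{2\kappa}{\eta^2L}<1 .
\]
Fix $h$ for which every group has light mass at least $\sigma^2$. Write $Y_j=Y_{v,h,j}(s)$ for a uniform seed $s$.

\smallskip\noindent\emph{Moments.}
A monomial in the expansion of $Y_j^{2i}$ involves at most $2i$ edges and $2i$ signs. So for $2i\le k$, we may compute $\E Y_j^{2i}$ as if all edges and signs were independent. The variables $X_{v,b}$ are then independent and symmetric, so every product of them has nonnegative expectation. Keep only the products in which $i$ distinct light values occur twice each. This gives
\[
\E Y_j^{2i}\ge(2i-1)!!\,(\sigma^2-kL^{-4})^i\ge\tfrac12(2i-1)!!\,\sigma^{2i}.
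\]
The last step uses $\sigma^2\ge1/(4\kappa L^2)$ and the fact that $L$ is large.

\smallskip\noindent\emph{Choosing thresholds.}
Let $c_j(y)=-\ln\Prb[|Y_j|\ge y]$. On the support of $|Y_j|$ we have $0\le c_j\le\ln|S|\le L$.

Consider the linear program that chooses, for each $j$, a distribution of a threshold $y_j$ on this support. It minimizes $\sum_j\E\,c_j(y_j)$ subject to $\sum_j\E\,y_j\ge L\sigma\sqrt{2\kappa}$. By Lemma~\ref{lem:tilt}, its optimum is at most $L\kappa'$. A basic optimal solution has at most $L+1$ nonzero variables. Hence all the distributions are point masses, except possibly one that is supported on two points. Replace that one by its larger point. We obtain fixed thresholds $y_j\ge0$ with
\begin{equation}\label{eq:thresholds}
\sum_jy_j\ge L\sigma\sqrt{2\kappa},\qquad\sum_jc_j(y_j)\le L(\kappa'+1).
\end{equation}

\smallskip\noindent\emph{Choosing the row.}
The set $A_j=\{s\in S:|Y_j(s)|\ge y_j\}$ has density $e^{-c_j(y_j)}$. Let
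\[
n_j=\min\big\{|S|,\ \lceil e^{c_j(y_j)}/\eta\rceil\big\}.
\]
By \eqref{eq:thresholds} and the choice of $\kappa$,
\[
\sum_j\ln n_j\le L\big(\kappa'+1+\ln(2/\eta)\big)\le(1+2\eta)\kappa L .
\]
So every $\beta$ with $\beta_j\le n_j$ for all $j$ lies in $\mathcal B$.

Choose $s,s'\in S$ uniformly. Say that $j$ \emph{succeeds} if $s+\lambda_is'\in A_j$ for some $i\le n_j$. The points $s+\lambda_is'$ are uniform and pairwise independent. If $n_j<|S|$, Chebyshev's inequality shows that $j$ fails with probability at most $e^{c_j(y_j)}/n_j\le\eta$. If $n_j=|S|$, then $j$ can fail only when $s'=0$, which has probability $1/|S|\le\eta$.

By linearity of expectation, there are $s,s'$ for which the sum of $y_j$ over the successful $j$ is at least $(1-\eta)\sum_jy_j$. Let $\beta_j$ be a witnessing index if $j$ succeeds, and let $\beta_j=1$ otherwise. Choose $\xi$ so that all terms of \eqref{eq:row} are nonnegative. The resulting row gives
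\[
1\ge(1-\eta)L\sigma\sqrt{2\kappa}.
\]
Squaring and substituting for $\sigma^2$ proves the lemma.
\end{proof}

\begin{lemma}[Heavy values]\label{lem:heavy}
Suppose that $\norm{Mw}_\infty\le1$ and that the Label Cover instance has value at most $(\log m)^{-6}$. Then
\[
H:=\E_v\sum_{b\text{ heavy at }v}p_v(b)=O_\eta(L^{-2}).
\]
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:second}, $\sum_bp_v(b)\le1$ for every $v$, so at most $L^4$ values are heavy at $v$. The same lemma gives $\norm{w_u}_{\ell_2}\le1$ for every $u$.

Label the vertices independently as follows. Give $u$ the label $a$ with probability at least $w(u,a)^2$. Give $v$ a uniformly random heavy value, or an arbitrary label if it has none. An edge $e$ is satisfied with probability at least
\[
L^{-4}\sum_{b\text{ heavy at }v_e}\ \sum_{a\in\pi_e^{-1}(b)}w(u_e,a)^2 .
\]
Thus the expected $\mu$-measure of the satisfied edges is at least $L^{-4}H$. Since $\mu\le2/|E|$, it is also at most $2(\log m)^{-6}$. The claim follows from $L=\Theta_\eta(\log m)$.
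\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flat}]
It remains to check soundness. By homogeneity we may assume $\norm{Mw}_\infty=1$. By \eqref{eq:l2} and Lemmas~\ref{lem:light}, \ref{lem:heavy} and~\ref{lem:size},
\[
\norm{Mw}_{L_2}^2\le\frac{1+o(1)}{2(1-\eta)^3\kappa L}
\le\frac{(1+5\eta)(1+o(1))}{2(1-\eta)^3\ln N}
\le\frac1{(2-17\eta)\ln N}.
\]
Choose $\eta\le\eps/17$.
\end{proof}

\section{Approximability of Quadratic Programming}

\subsection{Reduction from Subspaces}

Let $M$ be a nonzero matrix with $N\ge3$ rows, and let $\Pi$ be the orthogonal projector onto its column space. Define
\[
W=\frac1N\Pi-(I-\Pi),\qquad t=N\lceil\ln N\rceil^2,\qquad n=Nt .
\]
Let $J$ be the $t\times t$ all-ones matrix. Let $A_M$ be the matrix $t^{-2}\,W\otimes J$ with its diagonal set to zero. If $M$ is rational, then $A_M$ is rational and computable in polynomial time. Note that $\ln n=(2+o(1))\ln N$.

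\begin{lemma}\label{lem:penalty}
Let $\delta=(\ln N)^{-2}$.
\begin{enumerate}
\item If $Mw\in\{-1,1\}^N$ for some $w$, then $\OPT(A_M)\ge1-\delta$.
\item If all rows of $M$ are unit vectors, then $\SDP(A_M)\ge1-\delta$.
\item If $\tau>1$ and $\norm{Mw}_\infty^2\ge\tau\norm{Mw}_{L_2}^2$ for every $w$, then $\OPT(A_M)\le\frac1{\tau-1}+\delta$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $x\in\{-1,1\}^{N\times t}$, let $f\in[-1,1]^N$ be the vector of averages of the $N$ blocks of $x$. Then
\[
x^TA_Mx=f^TWf-\frac{\tr W}{t},\qquad\text{and}\qquad\frac{|\tr W|}{t}\le\frac Nt\le\delta .
\]
For the first claim, take $x$ constant on each block with $f=Mw$. Then $f^TWf=1$.

For the second, let $G=MM^T$ and $X=G\otimes J$. This matrix is feasible, and $\Pi G=G$. Hence $\langle A_M,X\rangle=\langle W,G\rangle-\tr W/t=1-\tr W/t$.

For the third, let $r=\norm{f-\Pi f}_{\ell_2}$. Then $\norm{\Pi f}_\infty\le1+r$, and so
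\[
f^TWf=\norm{\Pi f}_{L_2}^2-r^2\le\frac{(1+r)^2}{\tau}-r^2\le\frac1{\tau-1}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
Apply Lemma~\ref{lem:penalty} to the matrix of Theorem~\ref{thm:flat}, with $\tau=(2-\eps)\ln N$. The ratio between the two cases is $(1-o(1))\tau=(1-\eps/2-o(1))\ln n$.
\end{proof}

\subsection{A Matching Rounding}

We now prove the algorithmic part of Theorem~\ref{thm:alg}, which also gives the upper bound on $K(K_n)$.

Let $A\ne0$. Then $\SDP(A)>0$, and we scale so that $\SDP(A)=1$. Let $X$ be an optimal solution. Both the relaxation and its dual are strictly feasible. So there is a diagonal matrix $D=\operatorname{diag}(D_1,\dots,D_n)$ with
\[
B:=D-A\succeq0,\qquad\sum_iD_i=1,\qquad\langle B,X\rangle=0 .
\]
Since $A$ has zero diagonal, $B_{ii}=D_i\in[0,1]$. If $D_i=0$, then row $i$ of $A$ vanishes and we discard that coordinate. Write $\norm y_D^2=\sum_iD_iy_i^2$, so that
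\begin{equation}\label{eq:split}
y^TAy=\norm y_D^2-y^TBy .
\end{equation}

The following lemma is the repair step. It shows that an error vector can be almost cancelled, as far as $B$ is concerned, by a correction that is small in every coordinate.

\begin{lemma}\label{lem:repair}
Let $e\in\R^n$ and $\Delta=\sum_i\sqrt{D_i}\,e_i^2$. By solving a linear system, one can find $u\in\R^n$ with
\[
\norm u_\infty\le\sqrt\Delta\qquad\text{and}\qquad(e-u)^TB(e-u)\le\Delta .
\]
\end{lemma}
\begin{proof}
Let $u$ minimize $(e-u)^TB(e-u)+\sum_i\sqrt{D_i}\,u_i^2$. The choice $u=e$ shows that the minimum is at most $\Delta$, which gives the second bound. At the minimum, $\sqrt{D_i}\,u_i=(B(e-u))_i$. By the Cauchy--Schwarz inequality for $B$,
\[
|(B(e-u))_i|\le\sqrt{B_{ii}}\,\sqrt{(e-u)^TB(e-u)}\le\sqrt{D_i}\,\sqrt\Delta .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:alg}: the algorithm]
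Let $T=\sqrt{\ln n}$ and sample $g\sim\mathcal N(0,X)$. Since $\langle B,X\rangle=0$, we have $Bg=0$ almost surely. Let $\bar g$ be $g$ with each coordinate clipped to $[-T,T]$, and let $e=g-\bar g$. Take $u$ and $\Delta$ from Lemma~\ref{lem:repair}, and set
\[
y=\bar g+u=g-(e-u).
\]

With $\varphi$ the standard Gaussian density,
\[
\E e_i^2=2\int_0^\infty r^2\varphi(T+r)\,dr\le2\varphi(T)\int_0^\infty r^2e^{-Tr}\,dr\le\frac{2}{\sqrt n\,T^3}.
\]
Since $\sum_i\sqrt{D_i}\le\sqrt n$, it follows that $\E\Delta\le2/T^3$.

Put $\gamma=(12/T^3)^{1/4}=o(1)$. By Markov's inequality, $\Prb[\Delta>\gamma^2]\le\gamma^2/6$. The variable $\norm g_D^2$ has mean $1$ and second moment at most $3$. By the Paley--Zygmund inequality, $\Prb[\norm g_D^2\ge1-\gamma]\ge\gamma^2/3$. So with probability at least $\gamma^2/6$, we have both $\Delta\le\gamma^2$ and $\norm g_D^2\ge1-\gamma$.

Assume this event. Then $\norm y_\infty\le T+\gamma$, and $y^TBy=(e-u)^TB(e-u)\le\gamma^2$. Also $\norm e_D\le\sqrt\Delta\le\gamma$, because $D_i\le\sqrt{D_i}$, and $\norm u_D\le\norm u_\infty\le\gamma$. By \eqref{eq:split},
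\[
y^TAy\ge\big(\sqrt{1-\gamma}-2\gamma\big)^2-\gamma^2=1-O(\gamma).
\]
Observation~\ref{obs:cube}, applied to $y/(T+\gamma)$, gives a $\pm1$ vector of value at least $(1-o(1))/\ln n$. The algorithm repeats the experiment $n$ times and returns the best vector found.

Finite precision causes no difficulty. With nearly optimal primal and dual solutions, $\E\,g^TBg=\langle B,X\rangle$ can be made smaller than any inverse polynomial. The bound on $\sqrt{y^TBy}$ then increases only by $\sqrt{g^TBg}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:alg}: the lower bound on $K(K_n)$]
Fix $0<\eps<1$, let $N$ be large, and let $d=\lceil\ln^2N\rceil$. Let the rows $a_1,\dots,a_N$ of $M$ be independent uniform unit vectors in $\R^d$. Put $\theta=\sqrt{(2-\eps)\ln N/d}$.

For a fixed unit vector $w$, the density of $\langle a_i,w\rangle$ at $r\in(-1,1)$ is at least $\frac12(1-r^2)^{d/2}$. Integrating over $[\theta,\theta+1/d]$ gives
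\[
\Prb[\langle a_i,w\rangle\ge\theta]\ge N^{-1+\eps/2-o(1)} .
\]
Take a union bound over a $1/d$-net of the sphere with at most $(3d)^d$ points. With probability $1-o(1)$, we have $\norm{Mw}_\infty\ge\theta-1/d$ for every unit vector $w$.

Next, the expected squared Frobenius norm of $\frac1NM^TM-\frac1dI$ is at most $1/N$. So with probability $1-o(1)$, we also have $\norm{Mw}_{L_2}^2\le(1+o(1))/d$ for every unit vector $w$.

Parts 2 and 3 of Lemma~\ref{lem:penalty} now apply with $\tau=(2-\eps-o(1))\ln N$. They give $K(K_n)\ge(1-\eps/2-o(1))\ln n$ for $n=N^2\lceil\ln N\rceil^2$. The remaining values of $n$ follow because $K(K_n)$ is nondecreasing.
\end{proof}

\subsection{Radius, Width and Correlation Clustering}

\begin{proof}[Proof of Corollary~\ref{cor:apps}]
For the matrix of Theorem~\ref{thm:flat}, equation \eqref{eq:l2} reads
\[
\norm{Mw}_{L_2}^2=\sum_u\omega_u\norm{w_u}_{\ell_2}^2,
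\]
where $\omega_u>0$ is the $\mu$-measure of the edges at $u$. Rescale each $w_u$ by a rational approximation of $\sqrt{\omega_u}$. The Euclidean radius of the polytope $\{w:\norm{Mw}_\infty\le1\}$ then equals $\flt(M)$, up to a factor as close to $1$ as we like.

In general, the width of $\{\pm a_i\}$ is $2\min_{\norm x_{\ell_2}=1}\max_i|\langle a_i,x\rangle|$. This equals $2/\rho$, where $\rho$ is the radius of the polytope defined by the $a_i$. This proves both hardness statements.

The matching algorithm is that of \cite{NRT}. Maximize $\tr X$ subject to $X\succeq0$ and $a_i^TXa_i\le1$ for all $i$. The optimum is at least $\rho^2$. For $g\sim\mathcal N(0,X)$,
\[
\tr X=\E\norm g_{\ell_2}^2\le\rho^2\,\E\max_i\langle a_i,g\rangle^2\le(2+o(1))\ln N\cdot\rho^2 .
\]

For the second part, recall that the correlation of a partition under weights $C_{ij}$ is the total weight of the pairs in the same part, minus the total weight of the pairs in different parts. Given $A$, let
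\[
C=A\otimes\begin{pmatrix}1&-1\\-1&1\end{pmatrix}.
\]
Its entries sum to zero, and $\OPT(C)=4\,\OPT(A)$ by Observation~\ref{obs:cube}. Partitions into at most two parts achieve correlation $\OPT(C)$.

If a partition has total weight $\Sigma$ inside its parts, then its correlation is $2\Sigma$. Giving each part an independent random sign shows that $\Sigma\le\OPT(C)$. Hence the maximum correlation lies between $4\,\OPT(A)$ and $8\,\OPT(A)$, and Theorem~\ref{thm:hard} applies.
\end{proof}

\appendix
\section{The Cost of Biasing a Group}\label{app:tilt}

\begin{proof}[Proof of Lemma~\ref{lem:tilt}]
Multiplying $Y$ by an independent sign changes neither the hypothesis nor the conclusion, so assume that $Y$ is symmetric. Let $\nu_0$ be its law, and put
\[
\psi(r)=\ln\E e^{rY},\qquad g=\sigma\sqrt{2\kappa},\qquad r_0=4g/\sigma^2 .
\]
For $0\le r\le r_0$, the number $x=r^2\sigma^2/2$ is at most $16\kappa=k/4$. The moment bounds give
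\[
\E e^{rY}\ge\frac12\sum_{i=0}^{k/2}\frac{x^i}{i!}\ge\frac14e^x .
\]
The second inequality is Markov's inequality for a Poisson variable of mean $x$. Thus
\begin{equation}\label{eq:mgf}
\psi(r)\ge r^2\sigma^2/2-\ln4\qquad(0\le r\le r_0).
\end{equation}

The function $\psi$ is convex, with $\psi(0)=\psi'(0)=0$. Since $r_0g=8\kappa\ge\ln4$,
\[
\psi'(r_0)\ge\frac{\psi(r_0)}{r_0}\ge2g-\frac{\ln4}{r_0}\ge g .
\]
So $\psi'(r)=g$ for some $r\in[0,r_0]$. Let $\nu$ have density $e^{rY-\psi(r)}$ with respect to $\nu_0$. Then $\E_\nu|Y|\ge\E_\nu Y=g$. By \eqref{eq:mgf},
\[
D(\nu\|\nu_0)=rg-\psi(r)\le rg-\frac{r^2\sigma^2}2+\ln4\le\frac{g^2}{2\sigma^2}+\ln4=\kappa+\ln4 .
\]

Finally, the definition of $c$ implies $\Prb_{\nu_0}[c(|Y|)\ge x]\le e^{-x}$ for all $x\ge0$. Hence $\E_{\nu_0}e^{(1-\eta)c(|Y|)}\le1/\eta$. By \eqref{eq:dv},
\[
(1-\eta)\,\E_\nu c(|Y|)\le\kappa+\ln(4/\eta).
\]
The threshold $y=|Y|$, with $Y$ drawn from $\nu$, has both required properties.
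\end{proof}

\end{document}
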